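\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage[margin=2.8cm]{geometry}
\newcommand{\IC}{\mathbb C}\newcommand{\IZ}{\mathbb Z}
\newcommand{\IP}{\mathbb P}\newcommand{\IB}{\mathbb B}
\newcommand{\cA}{\mathcal A}\newcommand{\cB}{\mathcal B}
\newcommand{\cM}{\mathcal M}\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\bd}{\mathbf d}\newcommand{\bla}{\boldsymbol\lambda}
\newcommand{\eps}{\varepsilon}\newcommand{\La}{\Lambda}
\newcommand{\wh}{\widehat}
\newcommand{\fp}[1]{[\![#1]\!]}\newcommand{\fl}[1]{(\!(#1)\!)}
\DeclareMathOperator{\Tr}{Tr}\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\End}{End}\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\rank}{rank}\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\Irr}{Irr}\DeclareMathOperator{\SL}{SL}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
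\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\begin{document}
\title[Isomonodromy systems with arbitrary singularities]
{Symmetries of isomonodromy systems\\ with arbitrary singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Weyl group and $\SL_2(\IC)$ symmetries of Boalch's simply-laced
isomonodromy systems will be extended to connections on the Riemann sphere
with any number of poles of any order, ramification and resonance being
allowed. Every automorphism of the Weyl algebra, and the reflection at every
loop-free node of the associated diagram, gives an isomorphism of
isomonodromy systems. These isomorphisms are defined on the full moduli
spaces, preserve the symplectic form, and preserve the $\tau$ functions up
to a factor depending only on the times.
\end{abstract}

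\maketitle
\tableofcontents

\section{Introduction}

The purpose of this article is to show that the symmetries of the
simply-laced isomonodromy systems persist for linear differential systems on
the Riemann sphere with arbitrary singularities.

One system of nonlinear equations may govern the isomonodromic deformations
of several quite different linear systems. The basic instance is Harnad's
duality \cite{Har}, which comes from the Fourier--Laplace transform. Boalch
\cite{B12} considered connections with any number of simple poles and one
unramified pole of order at most three, and encoded their local data in a
graph. His main theorem \cite[Theorem 1.1]{B12} says that the simple
reflections of the Kac--Moody Weyl group of the graph, and the group
$\SL_2(\IC)$, give isomorphisms between the resulting isomonodromy systems.
The proof rests on explicit Hamiltonians and explicit matrix presentations
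of modules over the Weyl algebra $A_1=\IC\langle z,\partial\rangle$.

Here there will be no restriction on the number, order or ramification of
the irregular poles, and the bundle need not be trivial. In place of
explicit formulae we will describe a connection by a triple $(M,E,\La)$. The
$A_1$-module $E$ is a space of Laurent series built from the formal data,
$\La\subset E$ is a lattice of power series, and $M\subset E$ is a submodule
almost complementary to $\La$. The isomonodromy flows move $\La$ and fix
$M$, and the symplectic form and $d\log\tau$ are traces of finite rank
operators. None of this distinguishes $z$ from $\partial$.

\subsection{Remarks on earlier work}

1) The closest result on the nonlinear equations is due to Yamakawa
\cite{Y16}, extending Woodhouse \cite{Wo}. He showed that Harnad duality
preserves isomonodromic families on trivial bundles when one side has
unramified nonresonant poles and is logarithmic at infinity, and deduced a
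similar statement for middle convolution. Poisson properties of that duality
appear in \cite{Y11}. At fixed times, the unramified moduli spaces were
related to quivers and Weyl groups by Hiroe--Yamakawa \cite{HY} and Hiroe
\cite{Hi}. The simply-laced symmetries were carried over to Stokes data in
\cite{B15}, and the Fourier isomorphisms of the Painlev\'e spaces are
studied in \cite{ES}. Rains \cite{Ra} has a different and very general
approach to such isomorphisms, to Poisson structures and to isomonodromy,
through sheaves on noncommutative surfaces.

2) Dou\c{c}ot \cite{D21}, extending \cite{BY}, attached a diagram to any
connection on $\IP^1$ and proved that it is $\SL_2(\IC)$ invariant. This
predicts many alternative Lax representations \cite{D21,D24}. The invariance
of the dimension goes back to Bloch--Esnault \cite{BE}. The interplay of the
Fourier transform with symplectic structures is raised as a question in
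\cite{DH}. To my knowledge the invariance of the Atiyah--Bott form and of
the $\tau$ functions, and the lifting of all the reflections of the diagram,
are new in this generality.

3) Several ideas below are borrowed. That the local Fourier transform leaves
the underlying topological vector space unchanged is the viewpoint of
\cite{BE,Ar}. Lemma \ref{lem:local} is a version, with lattices and
parameters, of the stationary phase formula (see \cite{Sa}). Points of the
Sato Grassmannian stable under $A_1$ are used in \cite{LS} to explain the
$p$--$q$ duality of two-dimensional gravity. Our traces are modelled on
Tate's residue \cite{Ta} and on the Grassmannian approach to $\tau$
functions \cite{SW}.

4) We work with algebraic families of connections, that is, with moduli
stacks. The isomorphisms therefore pass to coarse moduli spaces, such as the
quiver varieties of \cite{B12,HY}. Nothing will be claimed about the
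algebraic structure of the spaces of Stokes data or about hyperk\"ahler
metrics.

\subsection{Statement of the main result}

Let $\Theta$ be an admissible family of poles and exponential factors,
parameterised by a space of times $\IB$ (see \S\ref{sn:systems} for the
definitions). After attaching legs it determines a diagram with nodes
$\wh I$, and a symmetric bilinear form on $\IZ^{\wh I}$. Choose
$\bd\in\IZ^{\wh I}$ and $\bla\in\IC^{\wh I}$ with $\bla\cdot\bd=0$. Let
$$\cM_{st}(\Theta,\bla,\bd)\to\IB$$
be the moduli stack of stable connections with these local data, and
$\cM^*_{st}$ the open part where the bundle is trivial. There is an
isomonodromy connection on $\cM_{st}$, a two-form $\omega$ on its fibres,
and a one-form $\varpi$ on $\cM^*_{st}$ extending that of
Jimbo--Miwa--Ueno \cite{JMU}.

By an \emph{isomorphism of isomonodromy systems} we mean an algebraic
isomorphism over $\IB$ which preserves the isomonodromy connection, the form
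$\omega$ and the locus of trivial bundles, and changes $\varpi$ only by the
pullback of a regular one-form on $\IB$.

\begin{thm}\label{thm:main}
Let $\Theta$ be any admissible family, and suppose $(\bd,\bd)\ne2$.

$\bullet$ The form $\varpi$ is closed along every solution in $\cM^*_{st}$,
so $d\log\tau=\varpi$ defines $\tau$ functions.

$\bullet$ If $i\in\wh I$ is any node without loops and $\lambda_i\neq0$,
there is an isomorphism of isomonodromy systems
$$\cM_{st}(\Theta,\bla,\bd)\cong\cM_{st}(\Theta,r_i(\bla),s_i(\bd)),$$
where $s_i$ is the reflection at $i$ and $r_i$ is its dual.

$\bullet$ If $g$ is any automorphism of $A_1$, there is an isomorphism of
isomonodromy systems
$$\cM_{st}(\Theta,\bla,\bd)\cong\cM_{st}(g(\Theta),\bla,\bd)$$
over a dense open subset of $\IB$. For $g\in\SL_2(\IC)$ it exists over all
of $\IB$, provided each exponential factor at $\infty$ either has constant
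order $>2$, or has order $\le2$ and constant coefficient of $z^2$.
\end{thm}

In particular the ratio of corresponding $\tau$ functions is, up to a
constant, the same function of the times for all solutions. The excluded
case $(\bd,\bd)=2$ is that of rigid connections, where there are no
nonlinear equations. The symmetries of \cite{B12} are recovered by taking
the finite poles simple and the factors at $\infty$ quadratic with fixed
leading coefficients, and restricting to $\cM^*_{st}$. For general families
$\IB$ must be shrunk in the last statement: the factor $tz^3$, for instance,
has a Fourier transform whose rank drops at $t=0$.

The main step needs neither stability nor a condition on the degree. Call a
connection \emph{minimal} if it has no nonzero morphism to or from
$(\cO,d+b\,dz)$ for any $b\in\IC$. Every irreducible connection of rank
$\ge2$ is minimal. Consider the condition
\begin{equation}\tag{F}
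\text{each factor at $\infty$ involving a power of $z$ greater than $1$ has
constant order.}
\end{equation}

\begin{thm}\label{thm:fourier}
Suppose $\Theta$ satisfies {\rm(F)} and let $\wh\Theta$ be its Legendre
transform. For any residue orbits, the Fourier--Laplace transform is an
isomorphism of isomonodromy systems from the stack of minimal connections of
type $\Theta$ to the stack of minimal connections of type $\wh\Theta$ with
the same orbits.
\end{thm}

\section{The isomonodromy systems}\label{sn:systems}

\subsection{Local data}
Fix a smooth connected variety $\IB$ and a finite set $I$. For each $i\in I$
choose a pole $a_i$, which is either $\infty$ or a regular function on
$\IB$, an integer $n_i\ge1$, and an \emph{exponential factor}
$$q_i\in\zeta^{-1}\cO(\IB)[\zeta^{-1}],\qquad \zeta^{n_i}=z_{a_i},$$
where $z_a=z-a$ and $z_\infty=1/z$. These expressions need only be given
\'etale locally on $\IB$, with $\zeta$ determined up to a root of unity. A
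Puiseux polynomial has \emph{constant order} if it is nonzero and its
leading coefficient vanishes nowhere on $\IB$. The family
$\Theta=(a_i,n_i,q_i)$ is \emph{admissible} if:

1) any two poles are identical or nowhere equal,

2) among the $\sum_{a_i=a}n_i$ determinations of the factors at a pole $a$,
any two have a difference of constant order, and

3) each nonzero factor at a finite pole has constant order.

\noindent
We call $i$ \emph{tame} if $a_i\ne\infty$ and $q_i=0$, \emph{linear} if
$a_i=\infty$ and $q_i=bz$ with $b\in\cO(\IB)$, and \emph{wild} otherwise.

Let $R$ be a finitely generated $\IC$-algebra over $\IB$. A \emph{connection
of type $\Theta$} over $R$ is a vector bundle $\cV$ on $\IP^1_R$ with a
relative meromorphic connection $\nabla$, singular only at the poles, whose
formal completion at each pole $a$ (including $\infty$) has the form
$$\bigoplus_{a_i=a}(N_i,\ \nabla^i+dq_i).$$
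Here the $R\fp{z_a}$-module $N_i$ is a finitely generated projective module
over $R\fp\zeta$, and $\nabla^i$ is a logarithmic connection on it. By 2)
the decomposition and the actions of $\zeta$ are unique and are respected by
morphisms. By the Levelt--Turrittin theorem every algebraic connection on a
Zariski open subset of $\IP^1$ has an extension of this kind. Write $V$ for
the sections of $\cV$ away from the poles, and $K_i=N_i[\zeta^{-1}]$.

If $i$ is not tame put
$$L_i=\Res\nabla^i+(n_i-1)/2\ \in\End(N_i/\zeta N_i).$$
If $i$ is tame we require that $\Res\nabla^i=QP$ with $P$ a split surjection
and $Q$ a split injection, and put $L_i=PQ$. A finite pole without a tame
node is treated as having one with zero residue. To \emph{fix the residue
orbits} is to require each $L_i$ to be \'etale locally conjugate to a given
constant matrix. The pairs $(P,Q)$ with given $PQ$ form a smooth scheme on
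which the general linear group is transitive, so the tame residues are then
locally conjugate to constants as well.

\subsection{Diagrams}
Let $k_i$ be the pole order of $q_i$ in $\zeta$. If $a_i=a_j$, let
$\Irr_{ij}$ be the sum of the pole orders, in $z_{a_i}$, of the $n_in_j$
differences between determinations of $q_i$ and $q_j$. Following \cite{D21}
define a symmetric matrix by
$$B_{ij}=\begin{cases}
\Irr_{ij}-n_in_j+\delta_{ij}&\text{if } a_i=a_j=\infty,\\
\Irr_{ij}-n_in_j+\delta_{ij}-k_in_j-k_jn_i&\text{if } a_i=a_j\ne\infty,\\
n_i(n_j+k_j)&\text{if } a_i=\infty\ne a_j,\\
0&\text{if $a_i\neq a_j$ are both finite.}
\end{cases}$$
Attach to each $i\in I$ a leg, that is, a chain of nodes
$i=(i,1),(i,2),\dots,(i,l_i)$ joined by single edges. This extends $B$ to a
set of nodes $\wh I$. The bilinear form has matrix $2-B$. A node is
\emph{without loops} if $B_{ii}=0$. The reflections at such a node are
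$$s_i(\bd)=\bd-(\bd,\epsilon_i)\epsilon_i,\qquad
r_i(\bla)_j=\lambda_j-(\epsilon_i,\epsilon_j)\lambda_i,$$
where the $\epsilon_i$ are the basis vectors.

As in \cite[\S9]{B12}, the data $(\bla,\bd)$ prescribe the residue orbits
through
\begin{equation}\label{eq:ranks}
\rank\prod_{l<j}(L_i-\xi_{il})=d_{ij}\quad(1\le j\le l_i+1),\qquad
\xi_{il}=\lambda_{i1}+\dots+\lambda_{il},
\end{equation}
with $d_{i,l_i+1}=0$. These conditions define at most one orbit for each
$i$; if there is none the moduli stack is empty. The residue theorem gives
$\deg\cV=-\sum\Tr L_i=-\bla\cdot\bd$. A nonzero connection of degree zero is
\emph{stable} if every nonzero subconnection of smaller rank has negative
degree. On trivial bundles this is the stability of \cite{B12}. In families,
stability, minimality and triviality are imposed at each closed point.

\subsection{The three structures}
We write $\partial$ for the covariant derivative along $d/dz$, and
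$\eps^2=0$.

\emph{Isomonodromy.} Given a tangent vector $\delta$ to $\IB$, with values
in $R$, define an operator on each $K_i$ by
\begin{equation}\label{eq:T}
T=\delta q_i-\delta a_i\,\partial .
\end{equation}
Here $\delta q_i$ is taken at fixed $\zeta$, and $\delta a_i=0$ at $\infty$.
We have $[z,T]=\delta a_i$ and $[\partial,T]=d(\delta q_i)/dz$. Hence gluing
the lattices $(1+\eps T)N_i[\eps]$ to $V[\eps]$ gives a connection over
$R[\eps]$ whose times have moved by $\delta$. This is the horizontal lift of
$\delta$. A \emph{solution} is thus, as usual, a holomorphic family in which
$\nabla$ extends to a flat meromorphic connection whose time component is
$D=d_\IB+T$, in bases of the $N_i$ making $\nabla^i$ independent of the
times.

\emph{The two-form.} Take $R=\IC$. A first order deformation with fixed
times and orbits may be written as $\partial+\eps\alpha$ on $V[\eps]$. At
each pole there is a formal meromorphic endomorphism $g$ such that
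$1+\eps g$ carries the modules $N_i[\eps]$ to the deformed ones, compatibly
with $\zeta$ and the residues. Then $\beta=\alpha+[\partial,g]$ satisfies
$\beta\,dz\in\bigoplus\End_{\IC\fp\zeta}(N_i)\,d\zeta$. For two such
deformations put
\begin{equation}\label{eq:omega}
\omega=\sum_a\Res_a\Tr(g\beta'-g'\alpha)\,dz
      =\sum_a\Res_a\Tr(g\alpha'-g'\beta)\,dz .
\end{equation}
The two expressions agree by integration by parts, so $\omega$ is skew. The
first shows independence of the choice of $g$. The second, with the residue
theorem, shows independence of the trivialisation of the deformation of $V$.
This is the irregular Atiyah--Bott form (cf.\ \cite{B01}). In the
nonresonant case one may take $\beta=0$, and it is the Poincar\'e pairing on
the middle de Rham cohomology of $\End V$. For unramified connections
$d-\cA$ on a trivial bundle it is $-\sum\Res\Tr(\cA[g,g'])$, the usual
symplectic form on coadjoint orbits.

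\emph{The one-form.} If $\cV$ is trivial, write $\nabla=d-\cA$ and
$\cA=\cB\,dz$ in a global frame, and put
\begin{equation}\label{eq:varpi}
\varpi(\delta)=\sum_a\Res_a\Tr\Bigl(\delta q\,\cA
+\tfrac12\,\delta a\,\cB\cA\Bigr),
\end{equation}
where $\delta q$ is the formal endomorphism acting as $\delta q_i$ on $K_i$.
In the simply-laced case this is the Hamiltonian one-form of
\cite[\S\S5.3, 6]{B12}.

\section{The local Fourier transform}

The Fourier transform of an $A_1$-module is the same space with the
generators $\wh z=\partial$, $\wh\partial=-z$. Whenever it is used we assume
(F).

\subsection{Legendre transform}
At a node which is not tame write $z=a+\zeta^\rho$, where $\rho=n_i$ at a
finite pole, while $\rho=-n_i$ and $a=0$ at $\infty$. A wild factor can be
written $q=bz+q^\circ$, where $q^\circ$ has constant order $k\ge1$ in
$\zeta$, $k\neq-\rho$, and $b=0$ unless $k<-\rho$. Then
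$$w:=dq/dz=b+\gamma\zeta^{\wh\rho}+\cdots,\qquad \wh\rho=-k-\rho\ne0,$$
with $\gamma$ a unit. Choose a coordinate $\eta$ with $w=b+\eta^{\wh\rho}$.
The transformed node lies at $w=b$ if $\wh\rho>0$, and at $w=\infty$
otherwise. Its factor $\wh q$ is the polar part, in $\eta$, of $q-zw$. Thus
\begin{equation}\label{eq:legendre}
\wh q=-aw+\wh q^{\,\circ},\qquad
\wh q^{\,\circ}\equiv q^\circ-(z-a)(w-b)\mod\cO(\IB)\fp\zeta,
\end{equation}
and $\wh q^{\,\circ}$ again has constant order $k$. A tame node at $a$
becomes the linear node $-aw$, and the linear node $bz$ becomes a tame node
at $b$. This defines $\wh\Theta$.

\begin{lem}
The family $\wh\Theta$ is admissible and satisfies {\rm(F)}.
\end{lem}
\begin{proof}
Only condition 2) is not immediate. Let $\wh q_1,\wh q_2$ be two
determinations at the same pole, and $t\in\IB$. Their difference clearly has
constant order near $t$, unless they come from wild nodes at the same pole
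and $\wh q_1^{\,\circ},\wh q_2^{\,\circ}$ have the same leading term at $t$.
In that case the corresponding Puiseux series $z_1(w),z_2(w)$ are inverse to
$w_1=dq_1/dz$ and $w_2=dq_2/dz$, for two distinct determinations $q_1,q_2$
such that $q_1^\circ,q_2^\circ$ have the same leading term at $t$. By
admissibility the leading terms agree near $t$ too. Then $(z_1-z_2)dw$ and
$-(w_1-w_2)dz$ have the same leading term. Since $d(q-zw)=-z\,dw$, so do
$\wh q_1-\wh q_2$ and $q_1-q_2$.
\end{proof}

\subsection{Blocks}
Let $\La$ be a finitely generated projective $R\fp\zeta$-module with a
logarithmic connection, and let $\theta$ be the covariant derivative along
$\zeta\,d/d\zeta$. Let $A_1$ act on $E=\La[\zeta^{-1}]$ by
\begin{align*}
z&=a+\zeta^\rho,&\partial&=dq_i/dz+\rho^{-1}\zeta^{-\rho}\theta
 &&\text{if $i$ is not tame,}\\
z&=a+\zeta\theta,&\partial&=\zeta^{-1}&&\text{if $i$ is tame.}
\end{align*}
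An $A_1\otimes R$-module with a lattice, isomorphic to such a pair
$(E,\La)$, will be called a \emph{block} of type $i$. Put
$$L=\theta|_{\La/\zeta\La}+(\rho-1)/2,$$
taking $\rho=-1$ in the tame case. Formula \eqref{eq:T} defines an operator
$T$ on any block. An operator has \emph{valuation} $\ge l$ if it maps
$\zeta^j\La$ into $\zeta^{j+l}\La$ for all $j$.

\begin{lem}\label{lem:local}
The Fourier transform of a block, with the same lattice, is a block of the
Legendre transformed type with the same $L$. If $\wh T$ is the operator
\eqref{eq:T} of the transform, then $T-\wh T$ preserves $\La$.
\end{lem}
\begin{proof}
For tame and linear blocks this is read off from the formulae (replacing
$\zeta$ by $-\zeta$ in the linear case), and $T=\wh T$.

Suppose the block is wild. Let $\cP$ be the ring of series
$\sum_{j\ge j_0}\zeta^jp_j(\theta)$ with polynomials $p_j$ over $\cO(\IB)$,
where $\theta\zeta=\zeta(\theta+1)$. It acts on $E$. The term $\partial-w$
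has valuation $\wh\rho+k$. Conjugation by $1+\zeta^jp(\theta)$, $j\ge1$,
changes $\partial$ by
$$\gamma\zeta^{\wh\rho+j}\bigl(p(\theta+\wh\rho)-p(\theta)\bigr)$$
plus terms of higher valuation. This difference operator is surjective on
polynomials, and its kernel consists of the constants. So successive
approximation gives
$$U=1-\zeta^k\,\frac{\theta(\theta-\wh\rho)}{2\gamma\rho\wh\rho}
+O(\zeta^{k+1})\in\cP\qquad\text{with}\qquad U\partial U^{-1}=w,$$
and shows that the commutant of $w$ in $\cP$ consists of the scalar Laurent
series.

Put $w'=\zeta\,dw/d\zeta$. Since $[w,UzU^{-1}]=1$, the element
$UzU^{-1}+w'^{-1}\theta$ commutes with $w$, so it is a scalar series.
Computing $[U,z]$ from the displayed term of $U$ gives
$$-UzU^{-1}=w'^{-1}\Bigl(\theta-zw'+\frac{\rho-\wh\rho}2+f\Bigr),\qquad
f\in\zeta\cO(\IB)\fp\zeta .$$
Now $-zw'$ differs from $\zeta\,d\wh q/d\zeta$ by another element of
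$\zeta\cO(\IB)\fp\zeta$. Both errors are removed on multiplying $U$ on the
left by a scalar series $1+O(\zeta)$. Then $U$ identifies the transform with
the block having factor $\wh q$, lattice $\La$, and the original logarithmic
connection plus $\frac12(\rho-\wh\rho)\,d\zeta/\zeta$. This shift leaves $L$
unchanged.

Finally
$$T=\delta q^\circ+\delta b\,z-\delta a\,\partial,\qquad
\wh T=U^{-1}(\delta\wh q^{\,\circ})U+\delta b\,z-\delta a\,\partial .$$
At fixed $w-b$ the expression $q^\circ-(z-a)(w-b)$ is stationary in $z-a$.
So by \eqref{eq:legendre} the series $\delta\wh q^{\,\circ}-\delta q^\circ$
has no pole. Also $\delta q^\circ$ has valuation $\ge-k$, and $U$ is a
scalar times $1+O(\zeta^k)$. Hence $T-\wh T$ has valuation $\ge0$.
\end{proof}

\section{Connections as Weyl algebra modules}

\begin{defn}
A \emph{triple} over $R$ consists of a direct sum
$(E,\La)=\bigoplus_{i\in I}(E_i,\La_i)$ of blocks, an $R$-flat
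$A_1\otimes R$-module $M$, and a module map $M\to E$ such that the kernel
and cokernel of $M\to E/\La$ are finitely generated over $R$.
\end{defn}

The last condition is stable under base change, as it concerns a complex of
flat modules. It is unaffected by replacing $\La_i$ by $\zeta^j\La_i$. Over
$\IC$ the map $M\to E$ is injective, since $A_1$ has no nonzero finite
dimensional modules. For a tame or linear node $i$ consider the condition
\begin{equation}\tag{$*_i$}
\text{at each closed point, $M\cap\zeta^{-1}\La_i=0$ and
$M\to E_i/\zeta\La_i$ is onto.}
\end{equation}
Subscripts $a$, $\infty$ and $f$ will denote the sum of the blocks at $a$,
at $\infty$, and at all finite poles.

\begin{prop}\label{prop:dict}
Connections of type $\Theta$ are equivalent, compatibly with base change, to
triples satisfying $(*_i)$ at all tame nodes. The equivalence preserves the
$L_i$, and the complex $M\to E/\La$ computes the cohomology of $\cV(-1)$.
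\end{prop}

\begin{proof}
\emph{From connections to triples.} Write $\nabla$ for the covariant
derivative along $d/dz$, keeping $\partial$ for the generator of $A_1$. Let
$V_0$ be the sections of $\cV$ on the affine line, and
$V_{-1}=\{v\in V_0\mid\nabla v\in V_0\}$. The formal decomposition shows
that $V_0/V_{-1}$ is finitely generated projective over $R$ and commutes
with base change. Put
$$M=\frac{V_0[\partial]}{(\partial-\nabla)V_{-1}[\partial]},\qquad
E_f=\frac{V_0\fl{\partial^{-1}}}
{(\partial-\nabla)V_{-1}\fl{\partial^{-1}}},$$
where $z\cdot\partial^jv=\partial^j(zv)-j\partial^{j-1}v$. Let $\La_f$ be
the image of $V_0\fp{\partial^{-1}}$. If $V_0=V_{-1}\oplus W$ as
$R$-modules, then
$$M=V_0\oplus\partial W[\partial],\qquad E_f=W\fl{\partial^{-1}},\qquad
\La_f=W\fp{\partial^{-1}}.$$
So $M$ is flat and $M/V_0=E_f/\La_f$. The pair $(E_f,\La_f)$ is unchanged if
$V_0$ is replaced by its completion at the finite poles, so it splits
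according to the $N_i$.

If $i$ is wild, then $\sum\partial^{j}v_j\mapsto\sum\nabla^{j}v_j$
identifies its summand with $(K_i,N_i)$. If $i$ is tame, put
$N_i^-=\{v\in N_i\mid\nabla v\in N_i\}$. For $v\in N_i$ we have
$z_av\in N_i^-$, so $\partial z_av=(z_a\nabla+1)v$. Hence
$\theta=\partial z_a$ preserves $\La_i$, and acts as $L_i+1$ on
$\La_i/\partial^{-1}\La_i=N_i/N_i^-$. This is a tame block. At infinity take
$(E_i,\La_i)=(K_i,z^{-1}N_i)$, with the map $M\to V\to E_\infty$. In all
cases $L=L_i$. The complex $M\to E/\La$ is quasi-isomorphic to
$V_0\to E_\infty/\La_\infty$, which computes the cohomology of $\cV(-1)$.

By the definition of $V_{-1}$, the submodule $V_1=V_0+\partial V_0$ of $M$
embeds in $V$, hence in $E_\infty$. This gives the first half of $(*_i)$ for
tame $i$, and the second half is clear. It also gives, for tame $i$,
\begin{equation}\label{eq:tame}
N_i^+/N_i^-\cong\zeta^{-1}\La_i/\zeta\La_i,\qquad
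\text{where }N_i^+=N_i+\nabla N_i .
\end{equation}

\emph{From triples to connections.} Put
$V_j=\ker(M\to E_f/\partial^j\La_f)$ for $j\ge-1$.

1) Let $\La'\subset E_f$ be the sum of $\zeta\La_i$ over the tame nodes and
$\zeta^l\La_i$ over the wild ones, for any $l$. We claim that
$M\to E_f/\La'$ is onto. The cokernel is finitely generated, so we may work
over $\IC$. Then it is a finite dimensional $\IC[z]$-module, whose primary
component at $a$ is the cokernel of $M\to E_a/\La'_a$. The wild blocks are
$z_a$-divisible, so they map to zero in it. What remains vanishes by
$(*_i)$. Consequently the $V_j$ are flat and commute with base change.

2) At a closed point, an element of $V_1$ killed by a power of $z-c$ has
zero component in every block on which $z-c$ is invertible. The only other
block is the tame one at $c$, if there is one. So $(*_i)$ shows that $V_1$
is torsion free over $\IC[z]$.

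3) For large $j$ the map $V_0\to E_\infty/z^j\La_\infty$ is onto, with
finitely generated projective kernel $V^{(j)}$. Multiplication by $z$
identifies consecutive quotients $V^{(j+1)}/V^{(j)}$. So the graded module
$\bigoplus V^{(j)}$ defines an $R$-flat coherent sheaf $\cV(-1)$ on
$\IP^1_R$, with sections $V_0$ on the affine line and completion
$\La_\infty$ at infinity. By 2) it is a vector bundle. As
$M/V_0=E_f/\La_f$ is supported at the poles, $\partial$ is a meromorphic
connection on it.

4) Fix a finite pole $a$, and let $(E^w,\La^w)$ be the sum of the wild
blocks there. The completion $N$ of $V_0$ at $a$ is the preimage of $\La_a$
in $M_a=R\fp{z_a}\otimes_{R[z]} M$. By 1) it maps onto $\La^w$; call the
kernel $N^0$. The operator $S=z_a\partial$ preserves the tame lattice, and
$S^{-1}$ has positive valuation on $E^w$. Therefore
\begin{equation}\label{eq:S}
\text{if $v\in N$ has wild component in $S^{-1}\La^w$, then $Sv\in N$.}
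\end{equation}
In particular $N^0$ is logarithmic. The connection on
$\Hom(E^w,N^0[z_a^{-1}])$ is then bijective, so there is a horizontal
splitting $\sigma:E^w\to N[z_a^{-1}]$. We have
$\sigma(S^{-j}\La^w)\subset N$ for large $j$, and \eqref{eq:S} lowers $j$
step by step to zero. So $N=N^0\oplus\La^w$.

5) Let $i$ be the tame node at $a$. The residue of $N^0$ factors as
$$N^0/z_aN^0\to\La_i/\zeta\La_i\to z_a^{-1}N^0/N^0,$$
the second map being induced by $\partial:V_0/V_{-1}\cong V_1/V_0$. The
first map is onto by 1). The second is injective at each closed point by 2),
hence split. So $\cV$ is a connection of type $\Theta$, and the two
definitions of $V_{-1}$ agree.

It follows that the natural map from the triple of $\cV$ to $(M,E,\La)$ is
bijective on the graded pieces of the filtrations by powers of $\partial$,
so it is an isomorphism. The other composite is the identity by
construction.
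\end{proof}

\begin{lem}\label{lem:min}
A connection is minimal if and only if its triple satisfies $(*_i)$ at all
linear nodes.
\end{lem}
\begin{proof}
Work over $\IC$ and let $q_i=bz$. Then $\partial-b$ has positive valuation
on $E_i$ and is injective on the other blocks. So the finite dimensional
space $M\cap\zeta^{-1}\La_i$ is nonzero exactly when it contains a nonzero
vector killed by $\partial-b$. Such vectors are the global sections of $\cV$
killed by $\partial-b$, that is, the morphisms from $(\cO,d+b\,dz)$.

Similarly $\partial-b$ is nilpotent on the cokernel of
$M\to E_i/\zeta\La_i$. So this is nonzero exactly when some nonzero
functional on $E_i$ kills $\zeta\La_i=z^{-2}N_i$, $M$ and $(\partial-b)E_i$.
Write the functional as $\Res_\infty f(\cdot)\,dz$, with
$f:E_i\to\IC\fl{1/z}$ linear over $\IC\fl{1/z}$. The three conditions say
that $f(N_i)\subset\IC\fp{1/z}$, that $f(M)\subset\IC[z]$, and that $f$
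intertwines $\nabla$ with $d+b\,dz$. Such maps are the morphisms
$\cV\to(\cO,d+b\,dz)$, since any morphism extends from $V_0$ to $M$.
\end{proof}

\begin{cor}\label{cor:equiv}
The Fourier transform is an equivalence between families of minimal
connections of types $\Theta$ and $\wh\Theta$. It preserves the residue
orbits, the degree, triviality of the bundle and, in degree zero, stability.
\end{cor}
\begin{proof}
By Lemma \ref{lem:local} it is an equivalence on triples, exchanging tame
and linear nodes and preserving $(*_i)$. Now apply Proposition
\ref{prop:dict} and Lemma \ref{lem:min}. The degree is the index of
$M\to E/\La$, and the bundle is trivial when this map is bijective.

Suppose $\cV$ is stable and its transform $\wh\cV$ is not. Choose a nonzero
saturated subconnection $\cW\subsetneq\wh\cV$ of degree $\ge0$ and of least
rank. It has type $\wh\Theta$, by the uniqueness of the formal
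decomposition. A nonzero morphism $\cW\to(\cO,d+b\,dz)$ would have kernel of
degree $\ge0$. So it would be injective, hence an isomorphism, contradicting
the minimality of $\wh\cV$. Thus $\cW$ is minimal. Its triple embeds in that
of $\wh\cV$, since on tame blocks the map modulo $\zeta$ is the inclusion of
the images of the residues. So its inverse transform is a nonzero
subconnection of $\cV$ of degree $\ge0$. By stability this is all of $\cV$,
a contradiction. The inverse transform is treated in the same way.
\end{proof}

\section{Invariance of the symplectic form}

Fix a minimal connection over $\IC$, with triple $(M,E,\La)$, and a first
order deformation with fixed times and orbits. Trivialise each deformed
lattice as $\La_i[\eps]$, compatibly with $\zeta$, so that $\theta$ varies
by an element of $\zeta\End\La_i$. On a tame block we ask that, modulo
$\zeta$, the trivialisation comes from one of $N_i$ with constant residue.
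On a linear block we ask the same for the transformed connection. Then $z$
and $\partial$ vary on $E$ by block diagonal operators $\dot z$ and
$\dot\partial$. On tame blocks $\dot\partial=0$ and $\val\dot z\ge2$. On the
others $\dot z=0$ and $\val\dot\partial\ge1-\rho$.

Call a linear map to $E$ \emph{bounded} if its image lies in some
$\zeta^{-j}\La$. A bounded endomorphism of $M$ has finite rank. For large
$j$ the map $M\to E/\zeta^{-j}\La$ is onto, so the deformation of $M$ may be
trivialised by $m\mapsto m+\eps\phi(m)$ with $\phi$ bounded. Then $z$ and
$\partial$ act on $M[\eps]$ as $z+\eps x$ and $\partial+\eps y$, where
\begin{equation}\label{eq:cocycle}
x=\dot z+[z,\phi],\qquad y=\dot\partial+[\partial,\phi],\qquad
[x,\partial]=[y,z].
\end{equation}
We will show that $\omega$ is given, for two such pairs $c=(x,y)$ and
$c'=(x',y')$, by
$$\langle c,c'\rangle=\Tr(xy')-\Tr(x'y).$$

In the resonant case $x$ and $y$ need not have finite rank, so the traces
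need a definition. Fix a large $j$. Take a basis of $M\cap\zeta^{-j}\La$
together with lifts of a monomial basis of $E/\zeta^{-j}\La$. Endomorphisms
of $M$ become matrices with finitely many nonzero entries in each column.
Say that a block diagonal operator on $E$ is a \emph{principal part} of
$S\in\End M$ if it differs from $S$ by a bounded map. Their matrices then
agree outside finitely many rows.

Suppose $S_1,\dots,S_l$ have principal parts, and that on each block one of
these vanishes or their valuations have positive sum. Then the sum
$$\Tr(S_1\cdots S_l):=\sum(S_1)_{m_1m_2}\cdots(S_l)_{m_lm_1}$$
is finite. Indeed a nonzero term must have an index in a finite exceptional
set, and column finiteness leaves finitely many choices for the other
indices. The sum is cyclically invariant, and it is the usual trace if the
product has finite rank. In particular, since $\rho+\wh\rho=-k$, the pairing
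is defined for all pairs whose principal parts satisfy
\begin{equation}\label{eq:vals}
\begin{gathered}
y=0\text{ on tame blocks},\qquad x=0\text{ on linear blocks},\\
\val x\ge1-\wh\rho\ \text{ and }\ \val y\ge1-\rho\text{ on wild blocks.}
\end{gathered}
\end{equation}

\begin{lem}\label{lem:inv}
The number $\langle c,c'\rangle$ is independent of $\phi,\phi'$ and is
unchanged by the Fourier transform.
\end{lem}
\begin{proof}
Let $\xi\in\End M$ have a principal part supported on the wild blocks, of
valuation $\ge k+1$ on each. Then $c_\xi=([z,\xi],[\partial,\xi])$ satisfies
\eqref{eq:vals}. We claim that it pairs to zero with any $c$ satisfying
\eqref{eq:vals} and $[x,\partial]=[y,z]$. By linearity we may suppose the
principal part of $\xi$ is supported on one block. Replace $z,\partial$ by
$z-a,\partial-b$, which have valuations $\rho,\wh\rho$ there. Cyclic
invariance then applies to each product in
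$$\langle c,c_\xi\rangle=\Tr(x[\partial,\xi])-\Tr([z,\xi]y)
=\Tr\bigl(\xi([x,\partial]-[y,z])\bigr)=0.$$

Changing $\phi$ adds to $c$ some $c_\xi$ with $\xi$ of finite rank, which
proves the first assertion. To pass to the Fourier transform, we change the
trivialisation of each wild block by $1+\eps U^{-1}\dot U$, where $\dot U$
is the variation of the operator $U$ of Lemma \ref{lem:local}. Since $U$ is
a scalar times $1+O(\zeta^k)$ and the variation of $\theta$ has positive
valuation, $\val U^{-1}\dot U\ge k+1$. So again $c$ changes by some $c_\xi$.
It remains to replace $(x,y)$ by $(y,-x)$, which preserves the pairing.
\end{proof}

\begin{prop}\label{prop:omega}
We have $\omega=\langle c,c'\rangle$. Hence the Fourier transform preserves
$\omega$.
\end{prop}
\begin{proof}
Choose $g,g'$ in \eqref{eq:omega} compatibly with our trivialisations. We
first compute with $V$ in place of $M$. Let $\pi:\bigoplus K_i\to V$ be a
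projection whose kernel lies in the sum of the $N_i$ at finite poles and the
$z^jN_i$ at $\infty$, for some large $j$. Put $\xi=\pi g$, and trivialise
the deformation of $V$ by $1+\eps\xi$. Then $z$ and $\partial$ vary by
$$x=[z,\xi],\qquad y=\alpha+[\partial,\xi].$$
Since $\xi-g$ takes values in $\ker\pi$, the operator $x$ has finite rank
with image in $V_0$, and $y-\beta$ is bounded. From $[x',\partial]=[y',z]$
we get $\Tr(x'y)=\Tr(x'\alpha)-\Tr(\xi[z,y'])$. Therefore
$$\Tr(xy')-\Tr(x'y)=\Tr[z,\xi y'-\xi'\alpha]=\Tr[z,\pi f],
\qquad f=g\beta'-g'\alpha,$$
because $\xi y'-\pi g\beta'$ has finite rank. The last trace is unchanged if
$\pi$ is altered by a finite rank map. So we may choose a frame of $V$ and
let $\pi$ be the sum of the polar parts at the finite poles and the
polynomial part at $\infty$. Then $[z,\pi f]$ sends $v$ to the constant
vector $\sum_a\Res_a(fv\,dz)$. Its trace is $\sum_a\Res_a\Tr f\,dz=\omega$.

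Now we compare with $M$. The residues are constant, so the trivialisation
just used restricts to $V_0$ and to $V_1\subset V$, and by \eqref{eq:tame}
the corresponding map $\phi$ on $V_1$ has its components at the finite poles
in $\La_f$. As $M\to E/(z^j\La_\infty\oplus\La_f)$ is onto for large $j$, we
may extend it to a bounded $\phi$ on $M$ with the same property.

For this choice, \eqref{eq:cocycle} shows that the tame components of
$y'(M)$ lie in $\zeta^{-1}\La_i$. Since $\val\dot z\ge2$ on tame blocks and
$\dot z=0$ elsewhere, $xy'$ has finite rank and image in $V_0$. So, on $M$
as on $V$, its trace is that of the composite
$$V_0\xrightarrow{\ y'\ }V_1\xrightarrow{\ x\ }V_0 .$$
These two maps are the same in $M$ and in $V$. The same applies to $x'y$.
\end{proof}

\section{Isomonodromy and $\tau$ functions}

\begin{prop}\label{prop:imd}
The Fourier transform preserves horizontal lifts.
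\end{prop}
\begin{proof}
We claim that the horizontal lift of $\delta$ has triple
$$\bigl(M[\eps],\ E[\eps],\ (1+\eps T)\La[\eps]\bigr).$$
Conjugating by $1+\eps T$ shows that its blocks have the displaced types.
Its connection is $V[\eps]$ away from the poles and has the required lattice
at $\infty$. At a finite pole its lattice is the preimage of
$(1+\eps T)\La_a[\eps]$ in $M_a[\eps]$. By the presentation of $M$, the
module $M_a$ is the sum of the wild $K_i$ and a tame summand. So
\eqref{eq:T} defines an operator on $M_a$, compatible with the maps to $E_a$
and to $\bigoplus K_i$. The preimage is therefore
$(1+\eps T)\bigoplus N_i[\eps]$, which proves the claim. By Lemma
\ref{lem:local}, $T$ and $\wh T$ give the same lattice.
\end{proof}

Next we will write $\varpi$ as a trace. Let $N$ be a sum of some of the
$N_i$ at a pole $a$, and $K=N[z_a^{-1}]$. Put $N'=N$ if $a\ne\infty$, and
$N'=z^{-1}N$ if $a=\infty$. A $\IC\fp{z_a}$-basis $e$ of $N$ determines a
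trivial connection $d_e$, and hence an endomorphism valued form
$\cA_e=\cB_e\,dz=d_e-\nabla$. It also determines a projection
$\pi_e:K\to N'$, along the monomials not in $N'$. Let $h(e)$ be the residue
in \eqref{eq:varpi}, computed with $\cA_e$.

\begin{lem}\label{lem:h}
For any two bases,
$h(e)-h(e')=\Tr\bigl((\pi_e-\pi_{e'})T|_{N'}\bigr)$.
\end{lem}
\begin{proof}
Let $u$ be the local coordinate and $G(u)$ the matrix of $e'$ in the basis
$e$. Then $\pi_e-\pi_{e'}$ is the operator
$v\mapsto\Res_{u'=0}J(u,u')v(u')\,du'$, where
$$J(u,u')=\frac{1-G(u)G(u')^{-1}}{u'-u}.$$
(At $\infty$ use the bases $ue,ue'$ of $N'$.) This kernel is a power series,
and $J(u,u)\,du=dG\,G^{-1}=\cA_e-\cA_{e'}$. Hence for any
$\IC\fl u$-linear $f$,
$$\Tr\bigl((\pi_e-\pi_{e'})f|_{N'}\bigr)
=\Res\Tr\bigl(f(\cA_e-\cA_{e'})\bigr).$$
Modulo operators preserving $N'$, which do not contribute, $T$ equals
$f=\delta q+\frac12\delta a\,(\cB_e+\cB_{e'})$. This gives the formula.
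\end{proof}

Thus $h$ extends to a canonical affine function on the set of all
projections $\pi:K\to N'$, namely
$h(\pi)=h(e)+\Tr((\pi-\pi_e)T|_{N'})$. Write $h_i$ for this function when
$N=N_i$. Suppose $\cV$ is trivial, so that
$\bigoplus K_i=V\oplus\bigoplus N_i'$. At each pole the diagonal component
of the projection along $V$ is $\pi_e$, where $e$ is the global frame. Since
$T$ is block diagonal,
\begin{equation}\label{eq:sumh}
\varpi(\delta)=\sum_ih_i(\pi_i),
\end{equation}
where $\pi_i:K_i\to N_i'$ is the $i$th diagonal component of the projection
along $V$. The following observation will take care of resonance.

\begin{lem}\label{lem:scale}
Consider logarithmic connections
$\theta=\zeta\,d/d\zeta+C+\sum_{j\ge1}C_j\zeta^j$ with $C$ fixed. A
polynomial in the entries of the $C_j$ which depends only on the isomorphism
class of $\theta$ is constant.
\end{lem}
\begin{proof}
The operator $\exp(t\theta)$ commutes with $\theta$ and is semilinear for
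$\zeta\mapsto e^t\zeta$. So the isomorphism class is unchanged when each
$C_j$ is replaced by $c^jC_j$, with $c\neq0$. Let $c$ tend to $0$.
\end{proof}

\begin{prop}\label{prop:tau}
The Fourier transform changes $\varpi$ by the pullback of a regular one-form
on $\IB$.
\end{prop}
\begin{proof}
We have $E=M\oplus\La$. Let $p_i:E_i\to\La_i$ be the diagonal components of
the projection along $M$. If $i$ is not tame then $\pi_i=p_i$. If $i$ is
tame then $T=-\delta a\,\partial$ maps $N_i^-$ into $N_i$ and $N_i$ into
$N_i^+$. So $h_i(\pi_i)$ depends only on the projection induced on
$N_i^+/N_i^-$, and under \eqref{eq:tame} this is the one induced by $p_i$.
In either case we may regard $h_i$ as an affine function of a projection
$p:E_i\to\La_i$, satisfying
$$h_i(p)-h_i(p')=\Tr\bigl((p-p')T|_{\La_i}\bigr),$$
and then $\varpi(\delta)=\sum h_i(p_i)$.

The transformed one-form is likewise $\sum\wh h_i(p_i)$, with the same
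$p_i$. Since $T-\wh T$ preserves $\La_i$, the difference
$\kappa_i=h_i-\wh h_i$ is independent of $p$. It therefore depends only on
$\delta$ and on the isomorphism class of one logarithmic connection:
$\nabla^i$ if $i$ is tame or wild, and that of the transformed connection if
$i$ is linear. Computing it in any bases shows that it is a polynomial in
finitely many Taylor coefficients of this connection, and that it is regular
in the times. By Lemma \ref{lem:scale} it depends only on the times, on
$\delta$, and on the fixed conjugacy class of the residue.
\end{proof}

Corollary \ref{cor:equiv} and Propositions \ref{prop:omega}, \ref{prop:imd}
and \ref{prop:tau} prove Theorem \ref{thm:fourier}. The same method gives
the first part of Theorem \ref{thm:main}, for which (F) is not needed.

\begin{prop}
The restriction of $\varpi$ to a solution is closed.
\end{prop}
\begin{proof}
A family of projections $\pi:\bigoplus K_i\to\bigoplus N_i'$ turns
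$D=d_\IB+T$ into a connection $\pi D$ on $\bigoplus N'_i$. Its curvature
$F_\pi=-\pi D(1-\pi)D$ has finite rank. Two such connections differ by the
finite rank one-form $(\pi-\pi')T$. So the two-form $dh(\pi)-\Tr F_\pi$ is
independent of $\pi$, where $h(\pi)$ is the sum of the $h_i$ on the diagonal
components. As $D$ preserves $V$, the projection along $V$ has $F_\pi=0$.
Hence by \eqref{eq:sumh} this two-form is $d\varpi$.

On the other hand we may take $\pi$ block diagonal, and by Lemma
\ref{lem:scale} compute each block's contribution when
$\theta=\zeta\,d/d\zeta+C$ in some basis $f$. Use $\pi_e$ for the basis
$e=(\zeta^jf)_{0\le j<n_i}$. Then $T$ lowers the powers of $\zeta$, so $D$
preserves $\ker\pi_e$ and the curvature vanishes. Moreover every term of the
traces defining $h(e)$ has a pole of order at least two, so $h(e)=0$.
\end{proof}

\section{Automorphisms and reflections}

\begin{lem}\label{lem:twist}
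Let $p\in z\cO(\IB)[z]$ and $c\in\IC$, and let $a$ be the pole of a tame
node if $c\neq0$. Tensoring with $(\cO,d+dp+c\,dz/(z-a))$ is an isomorphism
of isomonodromy systems, for the correspondingly shifted local data, and
preserves stability.
\end{lem}
\begin{proof}
The bundle, its subconnections and the terms of \eqref{eq:omega} are
unchanged. The operator $T$ obeys the Leibniz rule on tensor products. The
rank one family is horizontal, being determined by its local data, so
horizontal lifts are preserved. The change in \eqref{eq:varpi} involves the
connection only through $\Tr\delta q$ and $\Tr\cA$. The rational form
$\Tr\cA$ is determined by its polar parts, so both are fixed by the local
data.
\end{proof}

From now on $(\bd,\bd)\ne2$. A stable connection which is not minimal is
isomorphic to $(\cO,d+b\,dz)$, and this has $(\bd,\bd)=2$. We will use
Dou\c{c}ot's theorem \cite{D21} that the Legendre transform preserves the
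integers $B_{ij}$. Under (F), Theorem \ref{thm:fourier} and Corollary
\ref{cor:equiv} then give
$$\cM_{st}(\Theta,\bla,\bd)\cong\cM_{st}(\wh\Theta,\bla,\bd).$$
The polynomial twists (the case $c=0$) also leave $B$, $\bla$ and $\bd$
unchanged.

\begin{proof}[Proof of the third part of Theorem \ref{thm:main}]
By Dixmier's theorem \cite{Di} the automorphisms of $A_1$ are generated by
the Fourier transform and the twists $\partial\mapsto\partial+p'(z)$.
Factorise $g$ in this way, and let $g(\Theta)$ be the result of the
corresponding operations on $\Theta$. At each step (F) holds on a dense open
subset of $\IB$, which proves the first assertion.

The group $\SL_2(\IC)$ is generated by the Fourier transform and the twists
by constant multiples of $z^2$. The stated condition implies (F), because a
nonintegral leading exponent is the order of a difference of two
determinations. The twists clearly preserve the condition. So does the
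Legendre transform, which sends order $\mu>1$ at $\infty$ to order
$\mu/(\mu-1)$, a leading term $cz^2$ to $-w^2/4c$, and finite poles to
factors of order $\le1$.
\end{proof}

For the reflections we need to move a given node to a tame one. The argument
is of Katz--Deligne--Arinkin type (compare \cite{D25}), but it avoids
M\"obius transformations, which would alter the diagram.

\begin{lem}\label{lem:rectify}
If $i\in I$ and $B_{ii}=0$, then a sequence of polynomial twists and Fourier
transforms, each defined over all of $\IB$, makes $i$ tame.
\end{lem}
\begin{proof}
Write $n=n_i$. If $i$ is wild at a finite pole then $\Irr_{ii}\le(n-1)k_i$,
so $B_{ii}<0$. We may thus assume $a_i=\infty$. If $n=1$, twist by $-q_i$.
Then (F) holds by admissibility, and the Fourier transform makes $i$ tame.

If $n>1$, let $\mu=u/v$, in lowest terms, be the largest nonintegral
exponent in $q_i$, and write $n=mv$. Twist away the terms of order greater
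than $\mu$. If $\mu<1$ then $\Irr_{ii}<n(n-1)$ and $B_{ii}<0$. So $u>v\ge2$.
Exactly $m^2v(v-1)$ ordered pairs of determinations have a difference of
order $\mu$, whence
$$0=B_{ii}\ge m^2u(v-1)-m^2v^2+1=m^2\bigl((u-v-1)(v-1)-1\bigr)+1 .$$
This forces $u=v+1$, and so $\mu<2$.

Now (F) holds. Indeed a leading exponent $>1$ of a factor $q_j$ at $\infty$
is either nonintegral, or is an integer $\ge2$ and so is the order of
$q_j-q_i$. The Fourier transform leaves $i$ at $\infty$, with ramification
$mu-mv=m<n$. We conclude by induction on $n$.
\end{proof}

\begin{proof}[Proof of the second part of Theorem \ref{thm:main}]
We follow the method of \cite[\S9]{B12}. For an endomorphism $X$ of a space
of dimension $u$, and scalars $\xi\ne\xi'$,
\begin{equation}\label{eq:swap}
\rank(X-\xi)+\rank(X-\xi')=u+\rank\bigl((X-\xi)(X-\xi')\bigr).
\end{equation}
At a leg node $(i,j)$ with $j>1$, the dual reflection exchanges
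$\xi_{i,j-1}$ and $\xi_{ij}$. Apply \eqref{eq:swap} to $L_i$ on the image of
$\prod_{l<j-1}(L_i-\xi_{il})$. It shows that the reflected data define the
same orbit in \eqref{eq:ranks}, so the two systems coincide.

Now let $i\in I$. The operations of Lemma \ref{lem:rectify} do not depend on
$(\bla,\bd)$ and preserve $B$, so we may assume $i$ is tame, at the pole
$a$. For $j\in I\setminus\{i\}$, the integer $B_{ij}$ is then $n_j$ if
$a_j=\infty$, is $-n_j$ if $a_j=a$, and is zero otherwise. Hence $N_i$ has
rank $u=\sum_{j\in I}B_{ij}d_j$.

Tensor with $d-\lambda_i\,dz/(z-a)$. For $j\ne i$ this adds
$B_{ij}\lambda_i$ to $L_j$, as $r_i$ requires. Before the twist, the residue
of $N_i$ satisfies conditions of the form \eqref{eq:ranks} for the scalars
$(0,\xi_{i1},\xi_{i2},\dots)$, with ranks $(u,d_{i1},d_{i2},\dots)$.
Subtract $\lambda_i=\xi_{i1}$ and exchange the first two scalars. By
\eqref{eq:swap} we obtain the scalars
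$$(0,\,-\lambda_i,\ \xi_{i2}-\lambda_i,\ \dots)\quad\text{with ranks}\quad
(u,\ u+d_{i2}-d_{i1},\ d_{i2},\ \dots).$$
These are the data $r_i(\bla)$, $s_i(\bd)$ on the $i$th leg. The inverse
twist reverses this calculation, and Lemma \ref{lem:twist} completes the
proof.
\end{proof}

\section{Examples}

\subsection{Supernova graphs with multiple edges}
Suppose the finite poles are tame and the factors at $\infty$ are
polynomials of any degree. Two nodes at $\infty$ are joined by
$\deg(q_i-q_j)-1$ edges, and no node has loops. The fibres of $\cM^*_{st}$
are the quiver varieties of \cite{HY}. Theorem \ref{thm:main} lifts every
simple reflection of the Kac--Moody Weyl group (with $\lambda_i\ne0$), and
all admissible deformations of the $q_i$ may be taken as times.

\subsection{A ramified node without loops}
Take the factor $z^{3/2}+tz^{1/2}$ at $\infty$ and a tame node at $0$. Then
$B_{11}=B_{22}=0$ and $B_{12}=2$. This is the affine $A_1$ diagram, and
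$\bd=(1,1)$ gives a ramified Lax pair for Painlev\'e II. Lemma
\ref{lem:rectify} makes the ramified node tame by a Fourier transform, a
cubic twist and a second Fourier transform.

\subsection{The $p$--$q$ duality}
Let $p,q\ge2$ be coprime, and take a single factor $z^{(p+q)/p}+\cdots$ of
ramification $p$ at $\infty$, with the lower coefficients as times. Then
$B_{11}=(p-1)(q-1)$. With multiplicity $d$ and any traceless residue orbit,
the Fourier transform identifies a system of rank $pd$ with one of rank
$qd$, together with their symplectic forms and $\tau$ functions. For $d=1$
this is the duality studied in \cite{LS}, and $(p,q)=(2,3)$ gives the Lax
pairs of ranks two and three for Painlev\'e~I.

\end{document}
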